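\documentclass[11pt]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks,citecolor=blue,linkcolor=red]{hyperref}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}{Question}

\newcommand{\T}{\mathcal T}
\newcommand{\Sol}{\mathcal S}
\newcommand{\Q}{\mathcal Q}
\newcommand{\Har}{\mathcal H}
\newcommand{\D}{\mathbb D}
\newcommand{\C}{\mathbb C}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\ev}{ev}

\title{Characterizing solenoids via the Teichm\"uller metric}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Given a tower of finite covers of a closed surface of genus at least $2$, the Teichm\"uller spaces of the covers form an increasing union, whose completion is the Teichm\"uller space of the associated solenoid. We show that every surjective isometry between two such spaces is induced by an equivalence of the towers, and hence by a homeomorphism of the solenoids. In particular, Royden's theorem holds for Sullivan's universal hyperbolic solenoid, which answers a question of \v{S}ari\'c. Along the way we show that the points coming from finite covers are detected by the local geometry of the completion.
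\end{abstract}

\maketitle

\section{Introduction}

A classical theorem of Royden \cite{Royden} says that every isometry of the Teichm\"uller space of a closed surface of genus at least $2$ comes from a homeomorphism of the surface. Earle--Kra \cite{EK} treated punctured surfaces. After work of Earle--Gardiner \cite{EG} and Lakic \cite{Lakic}, Markovic \cite{Markovic} proved the corresponding statement for biholomorphic maps between the Teichm\"uller spaces of all Riemann surfaces of non-exceptional type. These results leave out the Teichm\"uller spaces that Sullivan \cite{Sullivan} attached to inverse limits of finite covers.

A \emph{tower} is an infinite sequence
\[ \cdots \to S_2 \to S_1 \to S_0 \]
of unbranched covers, each of degree at least $2$, between closed, connected, orientable surfaces of genus at least $2$. We call the $S_n$ its \emph{levels} and the compositions $S_m\to S_n$ its \emph{bonding maps}. Its inverse limit is a \emph{solenoid}, and we write $\Sol$ for both the tower and the solenoid. The bonding maps induce isometric embeddings for the Teichm\"uller metric, so
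\[ \T_\infty(\Sol)=\bigcup_n \T(S_n) \]
is a metric space. We denote its completion by $\T(\Sol)$. If every finite cover of $S_0$ is covered by some level, then $\Sol$ is the \emph{universal hyperbolic solenoid}, and $\T(\Sol)$ is Sullivan's Teichm\"uller space of complex structures on $\Sol$ (see \cite{Sullivan, BNS, SaricSurvey}). In that case the following is one of the open problems in \v{S}ari\'c's survey \cite{SaricSurvey}.

\begin{question}\label{q:royden}
Is every isometry of $\T(\Sol)$ induced by a homeomorphism of $\Sol$?
\end{question}

Our first result gives a positive answer for every tower, with no regularity assumption on the covers. An \emph{equivalence} between towers $\Sol'$ and $\Sol$ is a sequence of covering maps
\begin{equation}\label{eq:equivalence}
\cdots \to S'_{m_2} \xrightarrow{\ a_2\ } S_{n_2} \xrightarrow{\ b_1\ } S'_{m_1} \xrightarrow{\ a_1\ } S_{n_1},
\end{equation}
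with $n_1<n_2<\cdots$ and $m_1<m_2<\cdots$, in which the composition of any two consecutive maps is a bonding map. The maps may reverse orientation. An equivalence defines a homeomorphism $\Sol'\to\Sol$, and pulling back hyperbolic metrics gives a surjective isometry $\T(\Sol)\to\T(\Sol')$.

\begin{theorem}\label{thm:main}
Let $\Sol$ and $\Sol'$ be towers. Every surjective isometry $\T(\Sol)\to\T(\Sol')$ is induced by an equivalence of towers.
\end{theorem}

For the universal solenoid the Teichm\"uller and Kobayashi metrics agree \cite{SaricQC}, so biholomorphic maps are isometries.

\begin{corollary}\label{cor:universal}
Every surjective isometry, and every biholomorphic automorphism, of the Teichm\"uller space of the universal hyperbolic solenoid is induced by a homeomorphism of the solenoid.
\end{corollary}

The main difficulty is that an isometry of the completion has no evident reason to preserve the dense subset $\T_\infty(\Sol)$. This raises a second question.

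\begin{question}\label{q:finite}
Can the points of $\T(\Sol)$ that come from finite covers be recognized from the metric?
\end{question}

Our second result shows that an arbitrarily small neighborhood suffices.

\begin{theorem}\label{thm:finite}
Let $X\in\T_\infty(\Sol)$ and $Y\in\T(\Sol')$. If an isometry from a neighborhood of $X$ in $\T(\Sol)$ onto a neighborhood of $Y$ in $\T(\Sol')$ takes $X$ to $Y$, then $Y\in\T_\infty(\Sol')$.
\end{theorem}

\subsection{Motivation, the modular group, and equivalence of covers}

Much of the interest in the universal solenoid comes from its modular group, which consists of the mapping classes preserving a base leaf. This group is countable. Odden \cite{Odden} identified it with the abstract commensurator of a surface group, and Markovic--\v{S}ari\'c \cite{MS} studied its action on $\T(\Sol)$. As Sullivan observed, the density of its orbits is a restatement of the Ehrenpreis conjecture, now a theorem of Kahn--Markovic \cite{KM}. By Theorem \ref{thm:finite} the space $\T(\Sol)$ is nevertheless not homogeneous, even locally.

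One cannot ask the homeomorphisms in Corollary \ref{cor:universal} to preserve the base leaf. Indeed, the deck groups of a regular tower assemble into an uncountable profinite group that acts faithfully by isometries.

Theorem \ref{thm:main} also says that $\T(\Sol)$ determines the tower. For example, suppose that all degrees in one tower are powers of a prime $p$, and all degrees in another are powers of a different prime. Then their Teichm\"uller spaces are not isometric, since the maps $b_1,a_2,b_2,\dots$ in \eqref{eq:equivalence} would all have degree $1$.

Section \ref{sec:towers} adapts the last step of the method by which Aougab--Lahn--Loving--Xiao \cite{ALLX} characterize a regular cover by the curves that lift simply. They compare two covers through a common cover, and use a rigidity theorem to produce a second covering map between one pair of surfaces. They then show that the two covering maps induce the same embedding of Teichm\"uller spaces, and deduce that the covers are equivalent. We apply this last step infinitely many times, alternating between two towers. The rigidity theorem in \cite{ALLX} is that of Rafi--Schleimer \cite{RS} for the curve complex. Since an isometry need not match levels with levels, we use instead the classification of isometric embeddings due to Benirschke--Serv\'an \cite{BS}. This reduces Theorem \ref{thm:main} to Theorem \ref{thm:finite}.

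The closest earlier work to Theorem \ref{thm:finite} is Markovic's description of the linear isometries between spaces of quadratic differentials \cite{Markovic}. It does not apply directly. The cotangent space of $\T(\Sol)$ contains the integrable quadratic differentials on each leaf of $\Sol$, but it also contains differentials spread over uncountably many leaves. Moreover, for the universal solenoid, the map from $\T(\Sol)$ to the Teichm\"uller space of a leaf is not isometric, by McMullen \cite{McMullen}. We proceed as follows:
\begin{enumerate}
\item A local isometry yields a real-linear isometry of tangent spaces. This is a quantitative Mazur--Ulam argument, in the spirit of Gevirtz \cite{Gevirtz} and V\"ais\"al\"a \cite{Vaisala}.
\item The dual isometry sends differentials carried by one leaf to differentials carried by one leaf. Here we use the equimeasurability principle of Rudin \cite{Rudin} and Hardin \cite{Hardin}, which was brought into Teichm\"uller theory in \cite{Markovic}.
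\item Markovic's theorem then gives a conformal or anticonformal map on each leaf. These maps fit together continuously, and this forces $Y$ to come from a finite cover.
\end{enumerate}
We use the compactness of the levels throughout, and we do not treat towers of punctured surfaces.

\section{Preliminaries}

This section collects the results that we will quote. For background on Teichm\"uller theory see \cite{Gardiner, Nag}.

\subsection{Teichm\"uller space and finite covers}

Let $S$ be a closed orientable surface of genus at least $2$. We regard $\T(S)$ as the space of hyperbolic metrics on $S$ up to isotopy, with the Teichm\"uller metric $d$. It is complete, two distinct points are joined by a unique geodesic segment, and this segment extends to a unique geodesic line. A finite cover $p\colon\Sigma\to S$ induces an isometric embedding $p^*\colon\T(S)\to\T(\Sigma)$.

Conversely, Antonakoudis showed that an isometric embedding between finite-dimensional Teichm\"uller spaces is holomorphic or antiholomorphic. Benirschke--Serv\'an showed that in dimension at least $2$ such embeddings are covering constructions. In the absence of marked points the covers are unbranched, and the result takes the following form.

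\begin{theorem}[Antonakoudis \cite{Ant}, Benirschke--Serv\'an \cite{BS}]\label{thm:BS}
Let $S$ and $\Sigma$ be closed orientable surfaces of genus at least $3$. Every isometric embedding $\T(S)\to\T(\Sigma)$ equals $p^*$ for some covering map $p\colon\Sigma\to S$, which may reverse orientation.
\end{theorem}

We also need a hyperbolic metric with no hidden symmetries. Let $\D$ be the unit disk with its hyperbolic metric.

\begin{theorem}[Greenberg \cite{Greenberg}, Margulis \cite{Margulis}]\label{thm:generic}
If $S$ has genus at least $3$, then $S$ has a hyperbolic structure $\D/\Gamma$ for which $\Gamma$ is its own commensurator in the full isometry group of $\D$.
\end{theorem}

Indeed, outside a countable union of proper submanifolds of $\T(S)$, the group $\Gamma$ is a maximal Fuchsian group (see also \cite{Singerman}), it is not arithmetic, and $\D/\Gamma$ has no orientation-reversing isometry. A non-arithmetic lattice has finite index in its commensurator.

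\subsection{Quadratic differentials}

For a Riemann surface $L$, let $Q(L)$ be the Banach space of integrable holomorphic quadratic differentials, with the $L^1$ norm. It is infinite-dimensional unless $L$ has finite analytic type. If $L=\D/\Gamma$, then the Poincar\'e series
\[ \varphi\mapsto\sum_{\gamma\in\Gamma}(\varphi\circ\gamma)(\gamma')^2 \]
is a bounded linear map of $Q(\D)$ onto $Q(L)$. Polynomials are dense in $Q(\D)$, and $\sum_{\gamma\in\Gamma}\sup_{|z|\le r}|\gamma'(z)|^2$ is finite for each $r<1$.

\begin{theorem}[Markovic, \cite{Markovic}]\label{thm:Markovic}
Let $L$ and $M$ be Riemann surfaces that are not of finite analytic type. Every surjective complex-linear isometry $Q(L)\to Q(M)$ has the form $q\mapsto\theta\,\alpha^*q$, where $\alpha\colon M\to L$ is a biholomorphism and $|\theta|=1$.
\end{theorem}

Complex conjugation identifies $Q(L)$ with $Q(\overline L)$, where $\overline L$ is the mirror image of $L$. So an antilinear surjective isometry comes in the same way from an anticonformal map.

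\subsection{The Bers projection}

We view $L^\infty(\D)$, with its norm $\|\cdot\|$, as the space of Beltrami differentials. Let $\Har$ be the closed subspace of \emph{harmonic} ones, those of the form $(1-|z|^2)^2\overline{\psi(z)}$ with $\psi$ holomorphic. For $\|\mu\|<1$, let $w_\mu$ be the quasiconformal self-map of $\D$ that has Beltrami coefficient $\mu$ and fixes $0$ and $1$. When $\mu$ is understood, we write
\begin{equation}\label{eq:hat}
\widehat\nu=\left(\frac{\nu}{1-|\mu|^2}\,\frac{\partial w_\mu}{\overline{\partial w_\mu}}\right)\circ w_\mu^{-1},
\qquad
\|\nu\|_\mu=\|\widehat\nu\|=\left\|\frac{\nu}{1-|\mu|^2}\right\|.
\end{equation}
Composing the Bers projection with the linear map of Ahlfors--Weill gives the following.

\begin{theorem}[Ahlfors, Bers, Weill; see \cite{Gardiner, Nag}]\label{thm:Bers}
There is a holomorphic map $\beta$ from the open unit ball of $L^\infty(\D)$ to $\Har$, bounded in norm by $3$, with these properties.
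\begin{enumerate}
\item $\beta(\mu)=\beta(\mu')$ if and only if $w_\mu$ and $w_{\mu'}$ agree on $\partial\D$ up to postcomposition by a conformal automorphism of $\D$.
\item $\beta$ commutes with pullback by conformal automorphisms of $\D$, and $\beta(u)=u$ for $u\in\Har$ with $\|u\|<1$.
\item $D\beta_\mu(\nu)=0$ if and only if $\int_\D\widehat\nu\varphi=0$ for all $\varphi\in Q(\D)$.
\item If $\D/G$ is a closed surface, then $\beta$ identifies $\T(\D/G)$ with a domain in the space of $G$-invariant elements of $\Har$. The Teichm\"uller metric is the length metric of the Finsler norm whose value on a vector $v$ at $\beta(\mu)$, for $G$-invariant $\mu$, is the infimum of $\|\nu\|_\mu$ over all $G$-invariant $\nu$ with $D\beta_\mu(\nu)=v$.
\end{enumerate}
\end{theorem}

If $\widehat\nu$ descends to a surface $L=\D/\Gamma$, then the condition in (3) is equivalent to $\int_L\widehat\nu q=0$ for all $q\in Q(L)$. This follows by unfolding Poincar\'e series.

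\section{Towers and Isometries}\label{sec:towers}

In this section we deduce Theorem \ref{thm:main} from Theorem \ref{thm:finite}, whose proof in Sections \ref{sec:tangent} and \ref{sec:solenoid} is independent of it. The first lemma is the principle that concludes the proof of \cite[Theorem 1.1]{ALLX}. We need a version that compares the covering maps themselves, so we give an argument. This version fails in genus $2$ because of the hyperelliptic involution.

\begin{lemma}\label{lem:covers}
Let $p,q\colon\Sigma\to S$ be finite covers, where $S$ has genus at least $3$. If $p^*=q^*$ on $\T(S)$, then $p=q\circ\iota$ for some homeomorphism $\iota$ of $\Sigma$ isotopic to the identity.
\end{lemma}

\begin{proof}
Let $x=\D/\Gamma$ be a hyperbolic structure on $S$ as in Theorem \ref{thm:generic}. Since $p^*x$ and $q^*x$ define the same point of $\T(\Sigma)$, there is an isometry $\iota\colon(\Sigma,p^*x)\to(\Sigma,q^*x)$ isotopic to the identity. Then $p$ and $q\circ\iota$ are both local isometries from $(\Sigma,p^*x)$ to $\D/\Gamma$. Uniformize $(\Sigma,p^*x)$ as $\D/\Gamma_1$ so that $p$ lifts to the identity of $\D$, and let $c$ be a lift of $q\circ\iota$. Both $\Gamma_1$ and $c\Gamma_1c^{-1}$ have finite index in $\Gamma$. Hence $c\in\Gamma$, which means that $p=q\circ\iota$.
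\end{proof}

\begin{lemma}\label{lem:levels}
Let $\Phi\colon\T_\infty(\Sol)\to\T_\infty(\Sol')$ preserve distances. For each $n$ there is an $m$ with $\Phi(\T(S_n))\subset\T(S'_m)$.
\end{lemma}

\begin{proof}
The closed sets $\T(S_n)\cap\Phi^{-1}(\T(S'_m))$ cover $\T(S_n)$. By Baire's theorem, one of them contains a ball about some point $x$. Fix this $m$. Given $z\neq x$ in $\T(S_n)$, choose a point $y\ne x$ of the ball on the segment $[x,z]$. The points $\Phi(x),\Phi(y),\Phi(z)$ lie in a common $\T(S'_l)$ with $l\geq m$, and $\Phi(y)$ lies on the segment joining the other two. The line through $\Phi(x)$ and $\Phi(y)$ is contained in $\T(S'_m)$, so $\Phi(z)\in\T(S'_m)$.
\end{proof}

We can now prove the first theorem, whose statement we recall.

\medskip
\noindent\textbf{Theorem \ref{thm:main}. }\textit{Let $\Sol$ and $\Sol'$ be towers. Every surjective isometry $\T(\Sol)\to\T(\Sol')$ is induced by an equivalence of towers.}
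\medskip

\begin{proof}
Call the isometry $\Phi$. Theorem \ref{thm:finite}, applied to $\Phi$ and $\Phi^{-1}$, shows that $\Phi$ maps $\T_\infty(\Sol)$ onto $\T_\infty(\Sol')$. By Lemma \ref{lem:levels} there are strictly increasing sequences of positive integers $n_i$ and $m_i$ with
\[ \Phi(\T(S_{n_i}))\subset\T(S'_{m_i}), \qquad \Phi^{-1}(\T(S'_{m_i}))\subset\T(S_{n_{i+1}}). \]
All of these levels have genus at least $3$. Theorem \ref{thm:BS} provides covering maps $a_i\colon S'_{m_i}\to S_{n_i}$ and $b_i\colon S_{n_{i+1}}\to S'_{m_i}$ such that $a_i^*$ is a restriction of $\Phi$ and $b_i^*$ is a restriction of $\Phi^{-1}$.

There are now two covering maps from $S_{n_2}$ to $S_{n_1}$, namely $a_1\circ b_1$ and the bonding map, and both induce the inclusion $\T(S_{n_1})\subset\T(S_{n_2})$. By Lemma \ref{lem:covers}, they become equal after we precompose $b_1$ with a homeomorphism isotopic to the identity. This does not change $b_1^*$. In the same way we adjust $a_2$ so that $b_1\circ a_2$ is a bonding map, then $b_2$, and so on. Each map is adjusted at most once, and the result is an equivalence. The isometry it induces agrees with $\Phi$ on the dense set $\T_\infty(\Sol)$, and therefore everywhere.
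\end{proof}

\section{Completions and Tangent Spaces}\label{sec:tangent}

Fix a tower $\Sol$ and a point $Z\in\T_\infty(\Sol)$. We construct a chart for $\T(\Sol)$ centered at $Z$. Deleting finitely many levels changes neither the solenoid nor $\T(\Sol)$, so we may assume $Z\in\T(S_0)$. Using $Z$, write $S_n=\D/G_n$, where $G=G_0>G_1>\cdots$ and the bonding maps are the natural projections.

Let $B_n$ be the space of continuous $G_n$-invariant Beltrami differentials, and let $E_n=B_n\cap\Har$. Define closed subspaces of $L^\infty(\D)$ by
\[ B=\overline{\textstyle\bigcup_n B_n}, \qquad E=\overline{\textstyle\bigcup_n E_n}. \]
By Theorem \ref{thm:Bers}(2) and continuity, $\beta$ maps the unit ball of $B$ into $E$ and is the identity on the unit ball of $E$. So for $u\in E$ with $\|u\|\le 1/2$, the derivative $P_u=D\beta_u|_B$ is a projection of $B$ onto $E$. For $v\in E$, put
\[ F_u(v)=\inf\{\|\nu\|_u : \nu\in B,\ P_u\nu=v\}. \]

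\begin{lemma}\label{lem:chart}
There is a constant $C$ with the following properties.
\begin{enumerate}
\item If $\|u\|,\|u'\|\le1/2$, then $\frac16\|v\|\le F_u(v)\le2\|v\|$ and $F_{u'}(v)\le(1+C\|u-u'\|)F_u(v)$.
\item The Bers coordinates on the spaces $\T(S_n)$ extend to a bi-Lipschitz identification of the closed ball of radius $1/100$ in $E$ with a subset of $\T(\Sol)$. On this ball,
\[ \big|d(u,u')-F_u(u'-u)\big|\le C\|u-u'\|^2. \]
Every point at distance less than $1/600$ from $Z$ corresponds to an interior point of the ball.
\end{enumerate}
\end{lemma}

\begin{proof}
By the Cauchy estimates, $\|P_u\|\le6$ and $u\mapsto P_u$ is Lipschitz on the ball of radius $1/2$. This gives the lower bound for $F_u$, and the choice $\nu=v$ gives the upper bound. If $P_u\nu=v$, then $\nu'=\nu+(P_u-P_{u'})\nu$ satisfies $P_{u'}\nu'=v$. This proves (1).

Next we check that $F_u(v)$ is the Teichm\"uller norm when $u,v\in E_n$. That norm does not depend on the level in which it is computed. Given $\nu\in B$ with $P_u\nu=v$, approximate $\nu$ in norm by elements $\nu_j\in\bigcup_mB_m$. The differentials $\nu_j+(v-P_u\nu_j)$ lie at finite levels, project to $v$, and converge to $\nu$. So $F_u(v)$ is at least the Teichm\"uller norm. Conversely, a measurable $G_n$-invariant $\nu$ with $D\beta_u(\nu)=v$ is an almost everywhere limit of elements $\nu_j\in B_n$ with $\|\nu_j\|_u\le\|\nu\|_u$. Then $P_u\nu_j\to v$, because at level $n$ the derivative of $\beta$ is determined by the pairings with finitely many quadratic differentials. The same correction gives the reverse inequality.

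Now let $u,u'\in E_n$ have norm at most $1/100$, and put $\ell=\|u-u'\|$. The straight segment shows that $d(u,u')\le2\ell$ and $d(u,u')\le F_u(u'-u)+O(\ell^2)$. By the lower bound in (1), the geodesic from $u$ to $u'$ stays within norm distance $12\ell$ of $u$, and in particular in the ball of radius $1/2$. Hence $d(u,u')\ge\ell/6$. Along this geodesic the Finsler norm is at least $(1+12C\ell)^{-1}F_u$, so $d(u,u')\ge F_u(u'-u)-O(\ell^2)$. Likewise, a point $x\in\T(S_n)$ with $d(x,Z)<1/600$ has a coordinate of norm at most $6\,d(x,Z)$. None of the constants depends on $n$, so (2) follows on passing to completions and enlarging $C$.
\end{proof}

We think of $(E,F_u)$ as the tangent space at $u$. The next lemma will show that it is determined by the local metric geometry.

\begin{lemma}\label{lem:linear}
Let $\phi$ be a bi-Lipschitz bijection between neighborhoods of $0$ in two real Banach spaces, with $\phi(0)=0$. Suppose that
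\[ \big|\,\|\phi(v)-\phi(v')\|-\|v-v'\|\,\big|\le C\max(\|v\|,\|v'\|)^2. \]
Then there is a surjective linear isometry between the two spaces.
\end{lemma}

\begin{proof}
Let $r$ be small and let $\|a\|,\|b\|\le r$. Put $m=\frac12(a+b)$ and $m'=\frac12(\phi(a)+\phi(b))$. We claim that
\begin{equation}\label{eq:midpoint}
\|\phi(m)-m'\|=O(r^{3/2}).
\end{equation}
Let $\rho(x)=2m-x$ and $\rho'(x)=2m'-x$, and put $\tau=\phi^{-1}\rho'\phi$. On the ball of radius $3r$, the map $\tau$ is defined, satisfies $\tau^2=\mathrm{id}$, and changes distances by at most $\varepsilon=C_1r^2$, for a constant $C_1>0$. Both $\rho$ and $\tau$ exchange $a$ and $b$.

Let $k$ be the largest integer with $2^k\varepsilon\le r$. For $0\le j\le 2^k$, put $x_j=(\rho\tau)^j(m)$ and $x_{-j}=(\tau\rho)^j(m)$. By induction, $\|x_{\pm j}-a\|\le r+j\varepsilon\le2r$. So these points and their images under $\rho$ lie in the ball of radius $3r$, and the definition makes sense. We also have $\rho(x_j)=x_{-j}$. Writing $\delta_j=\|x_j-m\|$, we get $\|x_j-x_{-j}\|=2\delta_j$. Applying $\rho\tau$ to this pair $j$ times gives
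\[ \delta_{2j}\ge2\delta_j-j\varepsilon \qquad\text{for } 0<2j\le2^k. \]
Since $\delta_{2^k}\le3r<6\cdot2^k\varepsilon$, it follows that
\[ \delta_1\le2^{-k}\delta_{2^k}+\tfrac12k\varepsilon=O\big(r^2\log(1/r)\big). \]
On the other hand, $\delta_1=\|\tau(m)-m\|=2\|\phi(m)-m'\|+O(r^2)$. This proves \eqref{eq:midpoint}.

Taking $b=0$ in \eqref{eq:midpoint} shows that $\Lambda v=\lim_{j\to\infty}2^j\phi(2^{-j}v)$ exists for every $v$. The map $\Lambda$ fixes $0$ and preserves distances. By \eqref{eq:midpoint} it preserves midpoints, so it is linear. The same construction for $\phi^{-1}$ gives a map $\Lambda'$, and $\Lambda\Lambda'$ is the identity because $\phi$ is Lipschitz.
\end{proof}

\section{Solenoids and Quadratic Differentials}\label{sec:solenoid}

We keep the notation of Section \ref{sec:tangent}, and describe the dual of $(E,F_u)$ in terms of the solenoid.

The group $G$ acts on the Cantor set $K=\varprojlim G/G_n$. Let $o\in K$ be the point given by the trivial cosets. The solenoid is $\Sol=(\D\times K)/G$, and we write $[z,t]$ for its points. The \emph{leaves} are the images of the disks $\D\times\{t\}$. The leaf through $[z,t]$ is $\D/\mathrm{Stab}(t)$, a cover of $S_0$ of infinite degree.

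Each $\nu\in B$ determines a norm-continuous family $(\nu_t)_{t\in K}$ in $L^\infty(\D)$ with $\nu_o=\nu$ and $\gamma^*\nu_{\gamma t}=\nu_t$ for $\gamma\in G$. For $\nu\in B_n$ the family is locally constant, and in general it is a uniform limit of such families. In this way $B$ becomes a closed space of continuous sections of a Hermitian line bundle over $\Sol$. It contains all continuous sections, since its elements have no common zero and, by the Stone--Weierstrass theorem, it is a module over $C(\Sol)$.

Fix $u\in E$ with $\|u\|<1/100$, and put $w_t=w_{u_t}$. Since the $u_t$ are harmonic, they vary continuously with $t$ in the smooth topology on compact sets. By elliptic regularity the $w_t$ are diffeomorphisms, and $w_t(z)$ and $\partial w_t(z)$ are continuous in $(z,t)$. The homeomorphism $(z,t)\mapsto(w_t(z),t)$ defines new coordinates on $\D\times K$, which we call \emph{$u$-coordinates}. In these coordinates $G$ acts by conformal maps between the disks. So each leaf $L$ acquires a complex structure $L^u$. It is quasiconformally equivalent to $L$, and hence is not of finite analytic type.

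Formula \eqref{eq:hat}, applied on each disk, turns $\nu\in B$ into a Beltrami differential $\widehat\nu$ on every $L^u$. By equivariance and the density of $Go$ in $K$, we have $(P_u\nu)_t=D\beta_{u_t}(\nu_t)$ for all $t$. Theorem \ref{thm:Bers}(3) therefore gives
\begin{equation}\label{eq:kernel}
P_u\nu=0 \iff \int_\D\widehat\nu_t\,\varphi=0 \ \text{ for all } t\in K \text{ and } \varphi\in Q(\D).
\end{equation}

The dual of $(E,F_u)$ is the annihilator $\Q_u$ of $\ker P_u$ in the dual of $(B,\|\cdot\|_u)$. By the Riesz representation theorem, a functional $\sigma$ on $(B,\|\cdot\|_u)$ is integration of $\widehat\nu$ against a measure on $\Sol$ with values in the dual line bundle. Its norm is the total mass of the variation $|\sigma|$. We write $\sigma'\ll\sigma$ if $|\sigma'|$ is absolutely continuous with respect to $|\sigma|$. In that case the Radon--Nikodym derivative $\sigma'/\sigma$ is a complex-valued function on $\Sol$.

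In $u$-coordinates, $\sigma$ lifts to a complex Radon measure $\widetilde\sigma$ on $\D\times K$. Explicitly, for $\eta$ continuous with compact support, $\widetilde\sigma(\eta)=\sigma(\nu)$, where $\widehat\nu$ is the sum of the $G$-translates of $\eta$ as a Beltrami differential. The variation of $\widetilde\sigma$ is the lift of $|\sigma|$.

For a leaf $L$ and $q\in Q(L^u)$, the functional $\nu\mapsto\int_L\widehat\nu q$ has variation $|q|$. It belongs to $\Q_u$ by \eqref{eq:kernel}, because $q$ is a Poincar\'e series. Thus $Q(L^u)$ is isometrically embedded in $\Q_u$. Below, $dA$ denotes Euclidean area on $\D$.

\begin{lemma}\label{lem:measures}
The spaces $\Q_u$ have the following properties.
\begin{enumerate}
\item For each nonzero $\sigma\in\Q_u$ there is a finite measure $m$ on $K$, quasi-invariant under $G$, such that $|\widetilde\sigma|$ is equivalent to $dA\times m$. Every $\sigma'\in\Q_u$ with $\sigma'\ll\sigma$ has a lift of the form $\psi_t(z)\,dA(z)\,dm(t)$, with $\psi_t$ holomorphic for almost every $t$.
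\item When $u=0$, every functional on $B$ whose lift has this form belongs to $\Q_0$.
\item If $L$ is a leaf and $0\ne q\in Q(L^u)$, then $Q(L^u)=\{\sigma\in\Q_u:\sigma\ll q\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $m$ be the projection to $K$ of a finite measure equivalent to $|\widetilde\sigma|$. It is quasi-invariant because $|\widetilde\sigma|$ is invariant. Disintegrate $\widetilde\sigma'=\int\sigma'_t\,dm(t)$, where the $\sigma'_t$ are complex Radon measures on $\D$.

Let $U\subset K$ be clopen, let $\chi\in C_c^\infty(\D)$, and put $\eta(z,t)=1_U(t)\,\overline\partial\chi(z)$. On each disk, the sum of the translates of $\eta$ is a sum of uniformly bounded terms with bounded overlap. Each term is $\overline\partial$ of a compactly supported vector field. By Stokes' theorem and dominated convergence, the sum annihilates $Q(\D)$. Hence $\widetilde\sigma'(\eta)=0$ by \eqref{eq:kernel}. Let $U$ vary, and let $\chi$ run through a countable dense set. We find that $\overline\partial\sigma'_t=0$ for almost every $t$. By Weyl's lemma, $\sigma'_t=\psi_t\,dA$ with $\psi_t$ holomorphic. When $\sigma'=\sigma$, the choice of $m$ ensures that $\psi_t\not\equiv0$ for almost every $t$. This proves (1).

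For (2), let $K_n$ be the fiber of $K\to G/G_n$ containing $o$. The restriction of the functional to $B_n$ is the pairing with the holomorphic quadratic differential on $S_n$ whose lift is $\int_{K_n}\psi_t\,dm(t)$. So the functional vanishes on $B_n\cap\ker P_0$. The union of these subspaces is dense in $\ker P_0$, as one sees by applying $\mathrm{id}-P_0$ to $\bigcup_nB_n$.

For (3), apply (1) to $q$. Any $\sigma\ll q$ in $\Q_u$ is a finite measure on $L$ with holomorphic density, so it lies in $Q(L^u)$. The reverse inclusion holds because the zeros of $q$ are isolated.
\end{proof}

Now let $\Sol'$ be a second tower, with a chart of its own. We mark the objects attached to it by primes, and from here on $u$ denotes a point of $E'$ with $\|u\|<1/100$.

\begin{proposition}\label{prop:leaves}
Let $T\colon\Q'_u\to\Q_0$ be a surjective real-linear isometry. For each leaf $L$ of $\Sol'$ there is a leaf $M$ of $\Sol$ with $T(Q(L^u))=Q(M)$. The restriction of $T$ to $Q(L^u)$ is complex-linear or antilinear.
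\end{proposition}

\begin{proof}
Put $V=T(Q(L^u))$. Choose a countable dense $\mathbb Q(i)$-subspace $\mathcal D$ of $Q(L^u)$ and a nonzero element $q_1\in\mathcal D$. Let $m$ be the measure on $K$ that Lemma \ref{lem:measures}(1) attaches to $Tq_1$. Our goal is to show that $m$ has an atom.

\medskip
\emph{Step 1: The subspace $V$.} For measures $\sigma$ and $\tau$, the function $s\mapsto\|\tau+s\sigma\|$ of a real variable is differentiable at $0$ if and only if $\sigma\ll\tau$. Indeed, the absolutely continuous part of $\sigma$ gives a term that is differentiable by dominated convergence, and the singular part contributes $|s|$ times its norm. Hence $T$ and $T^{-1}$ preserve the relation $\ll$. By Lemma \ref{lem:measures}(3),
\begin{equation}\label{eq:band}
V=\{\sigma\in\Q_0:\sigma\ll\tau\}\qquad\text{for every nonzero }\tau\in V.
\end{equation}
In particular, $V$ is a complex subspace, and its nonzero elements are equivalent measures.

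By Lemma \ref{lem:measures}(1), the ratio $\sigma/\tau$ of two nonzero elements of $V$ is meromorphic on $m$-almost every disk $\D\times\{t\}$. We claim:
\begin{equation}\label{eq:ergodic}
\text{if $\sigma/\tau$ is constant on almost every disk, then $\sigma\in\C\tau$.}
\end{equation}
To see this, let $O\subset\C$ be Borel. The restriction of $\tau$ to the set where $\sigma/\tau\in O$ lies in $\Q_0$ by Lemma \ref{lem:measures}(2), and so in $V$. It is therefore zero or equivalent to $\tau$. As $O$ is arbitrary, $\sigma/\tau$ is constant almost everywhere.

\medskip
\emph{Step 2: Equimeasurability.} For $q\in Q(L^u)$, consider the functions $r_q=Tq/Tq_1$ on $\Sol$ and $r'_q=q/q_1$ on $L$. We show that for $|Tq_1|$-almost every $y\in\Sol$ there are $a,b\in\C$ and $x\in L$, with $q_1(x)\ne0$, such that
\begin{equation}\label{eq:pointwise}
r_q(y)=a\,r'_q(x)+b\,\overline{r'_q(x)}\qquad\text{for all }q\in\mathcal D.
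\end{equation}
Let $c$ range over the unit circle $\partial\D$, with arclength $dc$, and put
\[ \xi_q(y,c)=\frac{\re(c\,r_q(y))}{\re c}, \qquad \xi'_q(x,c)=\frac{\re(c\,r'_q(x))}{\re c}. \]
Give $\Sol\times\partial\D$ the measure $|Tq_1|\times|\re c|\,dc$, and give $L\times\partial\D$ the measure $|q_1|\times|\re c|\,dc$. The $L^1$ norms of $\xi_q$ and $\xi'_q$ are $4\|Tq\|$ and $4\|q\|$, which are equal. Both functions are real-linear in $q$, and $\xi_{q_1}=\xi'_{q_1}=1$. Hence
\[ \int|\xi_q-s|=\int|\xi'_q-s|\qquad\text{for all real } s. \]
Differentiating twice in $s$, in the sense of distributions, shows that $\xi_q$ and $\xi'_q$ have the same law. By linearity and the Cram\'er--Wold theorem, the families $(\xi_q)_{q\in\mathcal D}$ and $(\xi'_q)_{q\in\mathcal D}$ have the same joint law on $\mathbb R^{\mathcal D}$. The range of the second family is $\sigma$-compact, hence Borel. So for almost every $y$ and almost every $c$ there is a pair $(x,c')$, with $q_1(x)\ne0$, such that
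\begin{equation}\label{eq:xi}
\xi_q(y,c)=\xi'_q(x,c')\qquad\text{for all }q\in\mathcal D.
\end{equation}

Fix such a $y$. Using \eqref{eq:xi} for two values of $c$ that are independent over $\mathbb R$, we see that $q\mapsto r_q(y)$ extends from $\mathcal D$ to a continuous real-linear map $\ell\colon Q(L^u)\to\C$. With $\ell(q)$ in place of $r_q(y)$, equation \eqref{eq:xi} then holds for all $q\in Q(L^u)$. Since this space is infinite-dimensional, it contains some $q_0\neq0$ with $\ell(q_0)=\ell(iq_0)=0$. Every $x$ that occurs in \eqref{eq:xi} is a zero of $q_0$. There are only countably many zeros, so a single $x$ occurs for two independent values of $c$. Thus $\ell(q)$ is a real-linear function of $r'_q(x)$, which is \eqref{eq:pointwise}.

\medskip
\emph{Step 3: Complex linearity.} Put $T_\pm q=\frac12\big(Tq\mp iT(iq)\big)$ for $q\in Q(L^u)$. These maps take values in the complex subspace $V$, and their sum is $T$. By \eqref{eq:pointwise}, for $q\in\mathcal D$ and almost every $y$,
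\[ \frac{T_+q}{Tq_1}(y)=a\,r'_q(x), \qquad \frac{T_-q}{Tq_1}(y)=b\,\overline{r'_q(x)}. \]
In particular, $a$ and $b$ are the values at $y$ of $T_+q_1/Tq_1$ and $T_-q_1/Tq_1$.

Suppose that $T_+q_1$ and $T_-q_1$ are both nonzero. Then $T_+q/T_+q_1$ is almost everywhere the complex conjugate of $T_-q/T_-q_1$. Both ratios are meromorphic on almost every disk, so they are constant there. By \eqref{eq:ergodic}, $T(\mathcal D)$ lies in the complex span of $T_+q_1$ and $T_-q_1$. This is impossible, since $V$ is infinite-dimensional.

Hence $(a,b)=(1,0)$ almost everywhere or $(a,b)=(0,1)$ almost everywhere, and $T$ is accordingly complex-linear or antilinear on $Q(L^u)$. In the second case we replace $L^u$ by its mirror image and each $q$ by its conjugate. So we may assume the first case for the rest of the proof.

\medskip
\emph{Step 4: An evaluation map of rank at most one.} Write $\psi^q_t(z)\,dA\,dm$ for the lift of $Tq$. By \eqref{eq:pointwise}, for almost every $(z,t)$ there is an $x\in L$ with $q_1(x)\neq 0$ and
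\begin{equation}\label{eq:match}
\psi^q_t(z)=r'_q(x)\,\psi^{q_1}_t(z)\qquad\text{for all }q\in\mathcal D.
\end{equation}
Choose $q_2\in\mathcal D$ outside $\C q_1$. By \eqref{eq:ergodic}, the meromorphic function $R_t=\psi_t^{q_2}/\psi_t^{q_1}$ is nonconstant for a set of $t$ of positive measure. For almost every such $t$, the set of $x$ that satisfy \eqref{eq:match} for some $z$ has positive area. Indeed, its image under $r'_{q_2}$ contains the image under $R_t$ of a subset of $\D$ of full measure.

The triples $(z,t,x)$ satisfying \eqref{eq:match} form a Borel set, whose projections are universally measurable. By Fubini's theorem, there is a single $x\in L$ that occurs for a set of $t$ of positive measure. Measurable selection now gives a Borel set $U\subset K$ with $m(U)>0$ and a Borel map $\zeta\colon U\to\D$ such that $(\zeta(t),t,x)$ satisfies \eqref{eq:match} for all $t\in U$. After shrinking $U$, we may assume that $\zeta(U)$ is relatively compact in $\D$.

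Define $\ev\colon V\to L^1(U,m)$ by sending the measure with lift $\psi_t(z)\,dA\,dm$ to the function $t\mapsto\psi_t(\zeta(t))$. The mean value inequality shows that $\ev$ is bounded. By \eqref{eq:match}, it maps the dense set $T(\mathcal D)$ into $\C\cdot\ev(Tq_1)$. So $\ev$ has complex rank at most one. This remains true if $U$ is replaced by a subset.

\medskip
\emph{Step 5: Finding an atom.} For a bounded holomorphic function $\varphi$ on $\D$ and $\gamma\in G$, put
\[ e_\gamma(t)=\varphi(\gamma\zeta(t))\,\gamma'(\zeta(t))^2, \qquad c_\gamma=\sup_{t\in U}|e_\gamma(t)|. \]
Then $\sum_\gamma c_\gamma<\infty$.

We first choose $\varphi$. The elements of $Q(S_0)$ have no common zero. So for each $t\in U$ there is a monomial $\varphi_0$ whose Poincar\'e series over $G$ is nonzero at $\zeta(t)$. Splitting $G$ into cosets $\delta\,\mathrm{Stab}(t)$, we find a function $\varphi=(\varphi_0\circ\delta)(\delta')^2$ whose series over $\mathrm{Stab}(t)$ is nonzero at $\zeta(t)$. There are only countably many functions of this form. After shrinking $U$ to a subset of positive measure, we may therefore fix $\varphi$ and $\varepsilon>0$ with
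\[ \Big|\sum_{\gamma\in\mathrm{Stab}(t)}e_\gamma(t)\Big|\ge3\varepsilon\qquad\text{for all }t\in U. \]
Choose a finite set $J\subset G$ with $\sum_{\gamma\notin J}c_\gamma<\varepsilon$. For each $\gamma$, the complement of its fixed set in $K$ is a countable union of open sets that $\gamma$ moves off themselves. So after shrinking $U$ once more, each $\gamma\in J$ either fixes $U$ pointwise or satisfies $\gamma^{-1}U\cap U=\emptyset$.

For $h\in L^1(U,m)$, define
\[ \sigma_h(\nu)=\int_Uh(t)\int_\D\nu_t\,\varphi\,dA\,dm(t). \]
This functional lies in $\Q_0$ by \eqref{eq:kernel}. Its lift is
\[ \sum_{\gamma\in G}\varphi(\gamma z)\,\gamma'(z)^2\,h_\gamma(t)\,dA(z)\,dm(t), \]
where $h_\gamma m$ is the pushforward of $hm$ by $\gamma^{-1}$. Here we use the quasi-invariance of $m$. Hence $\sigma_h\ll Tq_1$, and $\sigma_h\in V$ by \eqref{eq:band}.

Each $h_\gamma$ has the same $L^1$ norm as $h$. For $\gamma\in J$, the restriction of $h_\gamma$ to $U$ equals $h$ if $\gamma$ fixes $U$ pointwise, and is zero otherwise. Therefore
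\[ \ev(\sigma_h)(t)=\Big(\sum_{\gamma\in J\cap\mathrm{Stab}(t)}e_\gamma(t)\Big)h(t)+\sum_{\gamma\notin J}e_\gamma(t)h_\gamma(t). \]
The coefficient of $h(t)$ has modulus at least $2\varepsilon$, and the last sum has $L^1$ norm at most $\varepsilon\|h\|_1$. So $h\mapsto\ev(\sigma_h)$ is injective. By Step 4, $L^1(U,m)$ is one-dimensional, and $m$ has an atom $t_0$.

Let $M$ be the leaf covered by $\D\times\{t_0\}$. Every element of $Q(M)$ is absolutely continuous with respect to $Tq_1$, so $Q(M)\subset V$. Taking $\tau\in Q(M)$ in \eqref{eq:band} and applying Lemma \ref{lem:measures}(3), we conclude that $V=Q(M)$.
\end{proof}

It remains to prove the second theorem, which we recall.

\medskip
\noindent\textbf{Theorem \ref{thm:finite}. }\textit{Let $X\in\T_\infty(\Sol)$ and $Y\in\T(\Sol')$. If an isometry from a neighborhood of $X$ in $\T(\Sol)$ onto a neighborhood of $Y$ in $\T(\Sol')$ takes $X$ to $Y$, then $Y\in\T_\infty(\Sol')$.}
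\medskip

The plan is as follows. The preceding results give a map $f\colon\Sol'\to\Sol$ defined one leaf at a time. Since $f$ comes from an isometry of tangent spaces, and not only of their duals, it is continuous. Uniform continuity then shows that the complex structure of $Y$ is invariant under one of the groups $G'_n$.

\begin{proof}
Center the chart for $\Sol$ at $X$, and center the chart for $\Sol'$ at a point of $\T_\infty(\Sol')$ at distance less than $1/600$ from $Y$. Let $u\in E'$ be the coordinate of $Y$, and let $\Phi$ be the given isometry written in these charts. By Lemma \ref{lem:chart}, the map $v\mapsto\Phi(v)-u$ satisfies the hypotheses of Lemma \ref{lem:linear} for the norms $F_0$ and $F'_u$. So there is a surjective real-linear isometry $\Lambda\colon(E,F_0)\to(E',F'_u)$. Its adjoint is the surjective real-linear isometry $T\colon\Q'_u\to\Q_0$ given by
\begin{equation}\label{eq:adjoint}
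\re\big((T\sigma)(v)\big)=\re\big(\sigma(\Lambda v)\big).
\end{equation}
By Proposition \ref{prop:leaves} and Theorem \ref{thm:Markovic}, the restriction of $T$ to each $Q(L^u)$ is induced, up to a unimodular constant, by a conformal or anticonformal map of $L^u$ onto a leaf of $\Sol$. Together these maps define $f\colon\Sol'\to\Sol$.

We claim that $f$ is continuous. For a point $y$ on a leaf $L$ of $\Sol'$, choose a holomorphic universal covering $\D\to L^u$ taking $0$ to $y$. Let $k_y\in Q(L^u)$ be the corresponding Poincar\'e series of $dz^2$. It is well defined up to a unimodular constant. For $v\in E'$, put
\[ N'_v(y)=\Big|\int_L\widehat v\,k_y\Big|. \]
If $y=[z,t]$ and $a=w_t(z)$, then unfolding gives
\[ N'_v(y)=\Big|\int_\D\widehat v_t(\omega)\,\frac{(1-|a|^2)^2}{(1-\overline a\omega)^4}\,dA(\omega)\Big|. \]
The functions $\widehat v_t(\omega)$ are uniformly bounded and continuous in $t$. By dominated convergence, $N'_v$ is continuous on $\Sol'$.

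Define $k_x$ and $N_v$ in the same way for $x\in\Sol$ and $v\in E$, using the complex structure $X$. Here $\widehat v=v$ is harmonic, so the mean value property gives $N_v=\frac\pi3|v|$. These continuous functions separate the points of $\Sol$. Indeed, two distinct points have distinct images in some level of genus at least $3$, and on that level some holomorphic quadratic differential vanishes at exactly one of the images. Since $\Sol$ is compact, the functions $N_v$ generate its topology.

By construction, $T$ maps the unimodular multiples of $k_y$ onto the unimodular multiples of $k_{f(y)}$. Maximizing \eqref{eq:adjoint} over these multiples gives $N_v\circ f=N'_{\Lambda v}$ for every $v\in E$. Thus $f$ is continuous, as claimed.

Let $g\colon\Sol'\to S_0$ be the composition of $f$ with the projection to $S_0$, and give $S_0$ the hyperbolic metric $X$. Since $f$ is conformal or anticonformal on the leaf through $[0,o']$, we can write
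\[ g([z,o'])=p(w_u(z)), \]
where $p\colon\D\to S_0$ is a locally isometric universal covering. The fibers of $\Sol'\to S'_n$ shrink uniformly as $n\to\infty$. By uniform continuity, there is an $n$ for which $g$ maps each fiber to a set of diameter less than the injectivity radius of $S_0$.

Let $\gamma\in G'_n$. The points $[\gamma z,o']$ and $[z,o']$ lie in the same fiber. So the maps $p\circ w_u\gamma w_u^{-1}$ and $p$ are homotopic along geodesic segments of bounded length. Lift this homotopy through $p$, starting at $w_u\gamma w_u^{-1}$. It ends at a deck transformation $\delta$ of $p$, which is a conformal automorphism of $\D$ at bounded hyperbolic distance from $w_u\gamma w_u^{-1}$. Hence $w_u\circ\gamma=\delta\circ w_u$ on $\partial\D$. The Beltrami coefficient of $w_u\circ\gamma$ is $\gamma^*u$, so parts (1) and (2) of Theorem \ref{thm:Bers} give
\[ \gamma^*u=\beta(\gamma^*u)=\beta(u)=u. \]
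Therefore $u\in E'_n$, and $Y\in\T(S'_n)$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ant} S.~M. Antonakoudis, \emph{Isometric disks are holomorphic}, Invent. Math. \textbf{207} (2017).

\bibitem{ALLX} T.~Aougab, M.~Lahn, M.~Loving, and Y.~Xiao, \emph{Characterizing covers via simple closed curves}, arXiv preprint, 2020.

\bibitem{BS} F.~Benirschke and C.~A. Serv\'an, \emph{Isometric embeddings of Teichm\"uller spaces are covering constructions}, Adv. Math. \textbf{452} (2024).

\bibitem{BNS} I.~Biswas, S.~Nag, and D.~Sullivan, \emph{Determinant bundles, Quillen metrics and Mumford isomorphisms over the universal commensurability Teichm\"uller space}, Acta Math. \textbf{176} (1996).

\bibitem{EG} C.~J. Earle and F.~P. Gardiner, \emph{Geometric isomorphisms between infinite dimensional Teichm\"uller spaces}, Trans. Amer. Math. Soc. \textbf{348} (1996).

\bibitem{EK} C.~J. Earle and I.~Kra, \emph{On isometries between Teichm\"uller spaces}, Duke Math. J. \textbf{41} (1974).

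\bibitem{Gardiner} F.~P. Gardiner, \emph{Teichm\"uller theory and quadratic differentials}, Wiley, 1987.

\bibitem{Gevirtz} J.~Gevirtz, \emph{Stability of isometries on Banach spaces}, Proc. Amer. Math. Soc. \textbf{89} (1983).

\bibitem{Greenberg} L.~Greenberg, \emph{Maximal Fuchsian groups}, Bull. Amer. Math. Soc. \textbf{69} (1963).

\bibitem{Hardin} C.~D. Hardin, Jr., \emph{Isometries on subspaces of $L^p$}, Indiana Univ. Math. J. \textbf{30} (1981).

\bibitem{KM} J.~Kahn and V.~Markovic, \emph{The good pants homology and the Ehrenpreis conjecture}, Ann. of Math. \textbf{182} (2015).

\bibitem{Lakic} N.~Lakic, \emph{An isometry theorem for quadratic differentials on Riemann surfaces of finite genus}, Trans. Amer. Math. Soc. \textbf{349} (1997).

\bibitem{Margulis} G.~A. Margulis, \emph{Discrete subgroups of semisimple Lie groups}, Springer, 1991.

\bibitem{Markovic} V.~Markovic, \emph{Biholomorphic maps between Teichm\"uller spaces}, Duke Math. J. \textbf{120} (2003).

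\bibitem{MS} V.~Markovic and D.~\v{S}ari\'c, \emph{Teichm\"uller mapping class group of the universal hyperbolic solenoid}, Trans. Amer. Math. Soc. \textbf{358} (2006).

\bibitem{McMullen} C.~McMullen, \emph{Amenability, Poincar\'e series and quasiconformal maps}, Invent. Math. \textbf{97} (1989).

\bibitem{Nag} S.~Nag, \emph{The complex analytic theory of Teichm\"uller spaces}, Wiley, 1988.

\bibitem{Odden} C.~Odden, \emph{The baseleaf preserving mapping class group of the universal hyperbolic solenoid}, Trans. Amer. Math. Soc. \textbf{357} (2005).

\bibitem{RS} K.~Rafi and S.~Schleimer, \emph{Curve complexes are rigid}, Duke Math. J. \textbf{158} (2011).

\bibitem{Royden} H.~L. Royden, \emph{Automorphisms and isometries of Teichm\"uller space}, in Advances in the theory of Riemann surfaces, Ann. of Math. Studies 66, Princeton Univ. Press, 1971.

\bibitem{Rudin} W.~Rudin, \emph{$L^p$-isometries and equimeasurability}, Indiana Univ. Math. J. \textbf{25} (1976).

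\bibitem{SaricQC} D.~\v{S}ari\'c, \emph{On quasiconformal deformations of the universal hyperbolic solenoid}, J. Anal. Math. \textbf{105} (2008).

\bibitem{SaricSurvey} D.~\v{S}ari\'c, \emph{The Teichm\"uller theory of the solenoid}, in Handbook of Teichm\"uller theory, Vol.~II, Eur. Math. Soc., 2009.

\bibitem{Singerman} D.~Singerman, \emph{Finitely maximal Fuchsian groups}, J. London Math. Soc. (2) \textbf{6} (1972).

\bibitem{Sullivan} D.~Sullivan, \emph{Linking the universalities of Milnor--Thurston, Feigenbaum and Ahlfors--Bers}, in Topological methods in modern mathematics, Publish or Perish, 1993.

\bibitem{Vaisala} J.~V\"ais\"al\"a, \emph{A proof of the Mazur--Ulam theorem}, Amer. Math. Monthly \textbf{110} (2003).

\end{thebibliography}

\end{document}
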